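\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\sA}{\mathsf{A}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Spontaneous Symmetry Breaking of Mean Curvature Flow]{Spontaneous Symmetry Breaking of Mean Curvature Flow through Conical Singularities}
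\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct one-ended self-expanders in $\R^5$ which are asymptotic to cones over $SO(3)$-orbits but are not $SO(3)$-invariant, and we show that cones over connected homogeneous hypersurfaces have no such self-expanders in lower dimensions. Our cones are also the asymptotic cones of invariant self-shrinkers. As an application, we obtain an $SO(3)$-invariant embedded $4$-sphere whose mean curvature flow passes through a single singular point and continues smoothly without that symmetry.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Sigma^n\subset\R^{n+1}$ be a smooth, properly embedded hypersurface with position vector $F$, unit normal $\nu$ and mean curvature $H=\langle\Delta F,\nu\rangle$. We consider the equation
\begin{equation}\label{eq:soliton}
H=\frac{\epsilon}{2}\langle F,\nu\rangle .
\end{equation}
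Its solutions are called \emph{self-expanders} when $\epsilon=1$ and \emph{self-shrinkers} when $\epsilon=-1$. We say $\Sigma$ is \emph{asymptotic} to a cone $\cC$ with smooth link if $\lambda\Sigma\to\cC$ smoothly, with multiplicity one, away from the origin as $\lambda\to0$. A self-shrinker $S$ and a self-expander $\Sigma$ asymptotic to the same cone $\cC$ together form a mean curvature flow (MCF)
\begin{equation}\label{eq:eternal}
\sqrt{-t}\,S\quad(t<0),\qquad \cC\quad(t=0),\qquad \sqrt t\,\Sigma\quad(t>0),
\end{equation}
whose only singular point is the space-time origin.

A smooth closed MCF keeps the symmetries of its initial data, by uniqueness. At a conical singularity uniqueness can fail. This was discovered by Angenent, Chopp and Ilmanen \cite{ACI} (see also Helmensdorfer \cite{Helm}), who asked whether a flow coming out of a rotationally symmetric double cone can be non-symmetric. Behind their question lies a more general one: does MCF keep a continuous symmetry when it passes through a singularity?

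The answer is positive in several settings. Graphical self-expanders asymptotic to round cones are rotationally symmetric by Ecker-Huisken \cite{EH}. Fong and McGrath \cite{FM} proved the same for mean-convex self-expanders with one round end or two coaxial ones, and Bernstein and Wang \cite[Lemma 8.3]{BW} proved it for stable ones. L. Chen used moving planes to treat all smooth flows out of a double cone \cite{LC1}, as well as certain Brakke flows of low entropy \cite{LC2}.

In the other direction, Shao and Zou \cite{SZ} found self-expanders of positive genus asymptotic to a rotationally symmetric cone in $\R^3$ with three ends. As Hoffman, Mart\'in and White \cite{HMW} point out, that cone is not the asymptotic cone of any self-shrinker. The cones studied in \cite{HMW} do come from self-shrinkers and can lose symmetry, but they also have three ends, and their symmetry groups are finite.

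In this article, we show that the answer to the general question is negative, even for a cone whose link is a single orbit of a connected group. Identify $\R^5$ with the traceless symmetric $3\times3$ matrices, with $|x|^2=\operatorname{tr}x^2$, and let $G=SO(3)$ act by conjugation. Put $r=|x|$, and define $\phi\in[-\frac\pi6,\frac\pi6]$ by writing the middle eigenvalue of $x$ as $\sqrt{2/3}\,r\sin\phi$. For $|\alpha|<\frac\pi6$, the cone
\[\cC_\alpha=\{0\}\cup\{\phi=\alpha\}\]
has as its link a $G$-orbit, which is one of Cartan's isoparametric hypersurfaces \cite{Cartan}. The cone $\cC_0=\{\det x=0\}$ is minimal, and the others are strictly mean-convex. Let $K\cong O(2)$ be the stabilizer of $V=\operatorname{diag}(1,1,-2)$. We prove the following:

\begin{theorem}\label{Tmain}
For each $m\geq1$, there are infinitely many $\alpha\in(0,\frac\pi6)$ such that $\cC_\alpha$ is the asymptotic cone of both:
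\begin{itemize}
\item a $G$-invariant self-shrinker $S$; and
\item $m$ pairwise non-congruent self-expanders, each of which has stabilizer exactly $K$ in $G$.
\end{itemize}
All of these hypersurfaces are smooth, connected and properly embedded, and have one end.
\end{theorem}

The resulting flows \eqref{eq:eternal} are $G$-invariant up to the singular time and never afterwards. They also occur as singularities of closed flows.

\begin{theorem}\label{Tclosed}
Let $S$ be as in Theorem \ref{Tmain}. There is a smooth MCF $M_t\subset\R^5$, $-T\leq t<0$, of $G$-invariant embedded $4$-spheres with the following property. For each self-expander $\Sigma$ in Theorem \ref{Tmain}, the flow extends to an integral Brakke flow on an interval $[-T,T']$, $T'>0$, such that:
\begin{itemize}
\item the flow is smooth, closed and embedded except at the space-time origin, where its parabolic blow-ups converge to \eqref{eq:eternal}; and
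\item $M_t$ is not $G$-invariant for any $t\in(0,T']$.
\end{itemize}
\end{theorem}

Rotating the part $t>0$ by elements of $G$ gives further continuations of the same smooth flow, whose forward blow-ups fill out a projective plane $G/K$. To our knowledge, this is the first example in which MCF loses a continuous symmetry at an isolated singularity.

The dimension in Theorem \ref{Tmain} cannot be lowered. The connected closed homogeneous hypersurfaces of $S^2$ and $S^3$ are round spheres and product tori. A hyperplane is its own unique self-expander, and the remaining cases are covered by the next result, which needs no convexity or stability.

\begin{theorem}\label{Trigid}
Let $c>0$ and $p,q\geq2$. A self-expander asymptotic to the round cone $\{y=c|x|\}\subset\R^n\times\R$ is $O(n)$-invariant. A self-expander asymptotic to $\{|x|=c|y|\}\subset\R^p\times\R^q$ is $O(p)\times O(q)$-invariant.
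\end{theorem}

Our approach to Theorem \ref{Tmain} is inspired by work of Angenent, Ilmanen and Vel\'azquez, described in \cite{Ilm}. There, oscillating Jacobi fields on unstable quadratic cones produce invariant self-shrinkers and self-expanders. The new feature of $\cC_0$ is a second oscillating Jacobi field, which is not invariant. The two fields oscillate in $\log r$ with frequencies $\sqrt5$ and $\sqrt2$. We prove a Liouville-type theorem for an invariant minimal hypersurface asymptotic to $\cC_0$, deform this hypersurface in the non-invariant direction, and turn small copies of the deformations into self-expanders. It then remains to match two parameters of the asymptotic cone with those of a self-shrinker. Green's identity supplies the transversality for this step, and the irrationality of $\sqrt{2/5}$ supplies the solutions. Our argument does not decide whether $\cC_0$ itself has a non-invariant self-expander.

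For Theorem \ref{Tclosed}, we prove an equivariant version of the realization theorems of Lee-Zhao \cite{LZ} and Chen-Lee-Sun-Zhao \cite{CLSZ}, and we continue the flow by a theorem of J. Chen \cite{JC}. The proof of Theorem \ref{Trigid}, whose first assertion is known, follows the reflection arguments of Schoen \cite{Schoen} and L. Chen \cite{LC1}.

These results may be compared with the situation for self-shrinkers and minimal hypersurfaces. By Wang's uniqueness theorem \cite{Wang}, a connected asymptotically conical self-shrinker has every symmetry of its cone. Thus in \eqref{eq:eternal} symmetry can only be lost forward in time. For minimal hypersurfaces, Simon and Solomon \cite{SS} proved rigidity over quadratic cones, while Chan \cite{Chan} constructed large families asymptotic to other minimizing cones.

\section{Invariant Hypersurfaces}

In this section, we construct an invariant minimal hypersurface $N$, estimate its curvature, and use it to produce the self-shrinkers. Throughout the article,
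\[\cC=\cC_0,\qquad \Gamma=\cC\cap S^4,\qquad \omega_0=\sqrt5,\qquad\omega_1=\sqrt2 .\]

The eigenvalues of $x$ are $\sqrt{2/3}\,r\sin(\phi+2\pi k/3)$, $k=0,\pm1$. The orbit space is a flat wedge with polar coordinates $(r,\phi)$, and we write $e_r,e_\phi$ for the corresponding unit vector fields. The orbits over the two walls are Veronese surfaces. The other orbits are copies of $G/D_2$, where $D_2$ is the diagonal subgroup. At a diagonal matrix, the generators of rotations about the three coordinate axes are orthogonal and have lengths $2rd_i$, where
\[d_1=\cos\phi,\qquad d_2=\sin(\tfrac\pi6+\phi),\qquad d_3=\sin(\tfrac\pi6-\phi).\]
Since $d_1d_2d_3=\frac14\cos3\phi$ and $d_i''=-d_i$, we have
\[\sum d_i'/d_i=-3\tan3\phi,\qquad \sum(d_i'/d_i)^2=6+9\tan^23\phi .\]

An invariant hypersurface is given by a profile curve in the wedge, with unit tangent $T=\cos\sigma\,e_r+\sin\sigma\,e_\phi$ and normal $\nu=-\sin\sigma\,e_r+\cos\sigma\,e_\phi$. Let a dot denote $r$ times the arclength derivative, and put
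\[s=\sin\sigma,\qquad z=\cos\sigma\tan3\phi .\]
The principal curvatures are $(\dot\sigma+s)/r$ and $(s-\cos\sigma\,d_i'/d_i)/r$, $i=1,2,3$. Hence \eqref{eq:soliton} becomes
\begin{equation}\label{eq:ode}
\dot r=r\cos\sigma,\qquad\dot\phi=s,\qquad\dot\sigma=-3z-\left(4+\tfrac\epsilon2r^2\right)s,
\end{equation}
and when $\epsilon=0$ we find
\begin{equation}\label{eq:A}
r^2|A|^2=6+6s^2+24sz+18z^2 .
\end{equation}
Where $|\sigma|<\frac\pi2$, we use $r$ as the parameter and $\by=(\phi,\psi)$, $\psi=\tan\sigma$, as the unknown:
\begin{equation}\label{eq:oder}
r\phi'=\psi,\qquad r\psi'=-(1+\psi^2)\left(3\tan3\phi+\left(4+\tfrac\epsilon2r^2\right)\psi\right).
\end{equation}
For $\epsilon=0$ the linearization at the origin is $r\by'=\sA\by$, where $\sA$ has eigenvalues $-2\pm i\omega_0$. As long as $|\by|\leq\frac14$, the vector $\bz=r^{-\sA}\by$ therefore satisfies
\begin{equation}\label{eq:z}
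|\bz'|\leq C\left(r^{-1}|\by|^2+|\epsilon|r\right)|\bz| .
\end{equation}

Let $N_\epsilon$ be the solution which leaves the wall $\phi=-\frac\pi6$ orthogonally at $r=1$. Its local existence is standard. As a graph $y(x)$ over the distance $x$ to the wall, it solves an equation $(xy'/\sqrt{1+y'^2})'=xf(x,y,y',\epsilon)$ with $f$ smooth. Picard iteration gives a unique solution, continuous in $\epsilon$, and elliptic regularity shows the hypersurface is smooth across the singular orbit. We write $N=N_0$.

\begin{lemma}[c.f. \cite{FK}]\label{LN}
$N$ is a properly embedded minimal hypersurface, diffeomorphic to a $2$-plane bundle over $\R P^2$. Its end is $\{\phi=u_N/r\}$, where
\[u_N=r^{-1}\re\left(Z_*r^{i\omega_0}\right)+O(r^{-5}),\qquad Z_*\in\C\setminus\{0\},\]
with corresponding estimates on all derivatives.
\end{lemma}

\begin{proof}
The function $I=\cos3\phi\cos\sigma$ vanishes initially and satisfies $\dot I=4s^2\cos3\phi$. So after leaving the wall, $(\phi,\sigma)$ remains in a compact subset of $(-\frac\pi6,\frac\pi6)\times(-\frac\pi2,\frac\pi2)$, and $r$ increases to infinity. By LaSalle's principle $(\phi,\sigma)\to(0,0)$. Since this point is a hyperbolic sink, $\by$ decays like a power of $r$. By \eqref{eq:z}, $\bz$ has a limit $\bz_0\neq0$, and $\bz=\bz_0+O(r^{-4})$. The derivative estimates follow from \eqref{eq:oder}.
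\end{proof}

The next estimate will control the higher Fourier modes on $N$. Define
\[\Lambda(\phi)=4\tan^2\phi+\cot^2\left(\tfrac\pi6+|\phi|\right).\]

\begin{lemma}\label{Lcurv}
On $N$ we have $r^2|A|^2<6+3s^2+\Lambda(\phi)$.
\end{lemma}

\begin{proof}
By \eqref{eq:A}, we must show $Q:=3s^2+24sz+18z^2<\Lambda$. Convexity of the cotangent gives $2\tan x+\cot(\frac\pi6+x)\geq1+\frac\pi6$ on $[0,\frac\pi6]$, so $\Lambda\geq\frac12(1+\frac\pi6)^2>1$. Since $(\phi,\sigma)$ spirals into the origin, $\phi$ has a first zero. We treat the arcs before and after it separately.

On the first arc $\sigma>0$, because $\dot\sigma>0$ wherever $\sigma=0$ and $\phi<0$. We may thus use $q=\frac12(1+\sin3\phi)\in(0,\frac12]$ as a parameter. Then $\cos^23\phi=4q(1-q)$ and $dI/dq=\frac83s$. We claim
\begin{equation}\label{eq:barrier}
\cos^2\sigma>\tfrac74q,\qquad\text{or equivalently}\qquad I>\sqrt7\,q\sqrt{1-q}.
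\end{equation}
This holds for small $q$ because $\frac83>\sqrt7$. At a first point of equality we would have
\[\tfrac83\sqrt{1-\tfrac74q}\leq\frac{\sqrt7\,(2-3q)}{2\sqrt{1-q}},\qquad\text{that is,}\qquad 4+52q-119q^2\leq0 ,\]
which is false on $[0,\frac12]$. This proves \eqref{eq:barrier}.

We also have $-s\leq z\leq0$ on this arc. Indeed, $z\to-\frac23$ and $s\to1$ as $q\to0$, so $\sigma+3\phi$ starts out positive, and its derivative at a zero with $\phi<0$ would be $2s>0$. If $|z|\geq s/6$, it follows that $Q\leq0$. If $|z|<s/6$, then $Q\leq3s^2$, and \eqref{eq:barrier} gives
\[\frac1{36}>z^2\geq\frac7{16}\cdot\frac{(1-2q)^2}{1-q}.\]
The right side decreases in $q$ and equals $\frac{25}{624}>\frac1{36}$ at $q=\frac8{21}$. Hence $q>\frac8{21}$, and $s^2<\frac13$ by \eqref{eq:barrier}. In both cases $Q<1<\Lambda$.

At the first zero of $\phi$, \eqref{eq:barrier} gives $s^2<\frac18$. So the trajectory lies in the hexagon
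\[\max\{|\sigma|,\,|4\phi|,\,|\sigma+4\phi|\}\leq\tfrac38 .\]
This hexagon is forward invariant. On the side $\sigma+4\phi=\frac38$ we have $\dot\sigma+4\dot\phi=-3z\leq0$. On the side $4\phi=\frac38$ we have $\dot\phi\leq0$. On the side $\sigma=\frac38$ we have $3|\phi|\leq\sigma$, and so $\dot\sigma\leq-s$. The other sides follow by symmetry.

In the hexagon, $|z|\leq\tan3|\phi|\leq\frac45|4\phi|$. Thus $Q\leq12(\sigma+4\phi)^2$ if $\sigma\phi\geq0$, and $Q\leq\max\{3s^2,18z^2\}$ if $\sigma\phi\leq0$. In both cases $Q\leq\frac{27}{16}$. Finally $\frac\pi6+|\phi|<\frac\pi5$ there, so $\Lambda>\cot^2\frac\pi5=1+\frac2{\sqrt5}>\frac{27}{16}$.
\end{proof}

We now construct the self-shrinkers. Self-shrinking ends asymptotic to isoparametric cones were constructed by Chang and Spruck \cite{CS}. We need complete examples, together with the asymptotics of their cone angles.

\begin{proposition}[c.f. \cite{Ilm}]\label{Pshrink}
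There is $B>0$ such that for every large integer $k$, there is a $G$-invariant self-shrinker $S_k$, diffeomorphic to $N$ and asymptotic to $\cC_{\alpha_k}$, where
\[\alpha_k=(B+o(1))\,e^{-4\pi k/\omega_0}.\]
\end{proposition}

\begin{proof}
We match two families of solutions of \eqref{eq:oder}, with $\epsilon=-1$, at $r=10$.

For the outer family, put $\phi=\alpha-\int_r^\infty\psi\,dt/t$ and consider the equation
\[\psi(r)=r^{-4}e^{r^2/4}\int_r^\infty t^3e^{-t^2/4}\left[3(1+\psi^2)\tan3\phi-\left(\tfrac12t^2-4\right)\psi^3\right]dt\]
in the space of continuous functions on $[10,\infty)$ with norm $\sup r|\psi|$. Its solutions solve \eqref{eq:oder}. We have $r^{-4}e^{r^2/4}\int_r^\infty t^3e^{-t^2/4}dt=2r^{-2}+8r^{-4}$. So the right side is smooth in $(\alpha,\psi)$ near $(0,0)$, and its $\psi$-derivative there has norm less than $\frac12$. The implicit function theorem gives a solution for each small $\alpha$. Its value $\mathbf{e}(\alpha)=\by(10)$ is $C^1$ in $\alpha$, with $\mathbf e(0)=0$. Also $\mathbf e'(0)\neq0$, since this is the value of a solution of the linearized system with $\phi\to1$ at infinity. Each solution has $\psi=O(r^{-2})$ and $r\psi'=O(1)$, hence $|A|=O(r^{-1})$. By the interior estimates for MCF, it is asymptotic to $\cC_\alpha$.

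For the inner family, let $\by_a$ be the profile of the self-shrinker $aN_{-a^2}$, and let $a\to0$. On $N_{-a^2}$, for fixed large $r_1$, we have $\bz(r_1)=\bz_0+O(r_1^{-4})+o(1)$. By \eqref{eq:z} and Gronwall's inequality, $\bz$ is bounded on $[r_1,10/a]$, and there
\[\bz=\bz_0+O(r_1^{-4}+a^2r^2)+o(1).\]
Put $\mathsf R_a=a^{-\sA-2}$, which is conjugate to rotation by the angle $\omega_0\log a$. Since $r_1$ is arbitrary, for $0<r\leq10$ we obtain
\[a^{-2}\by_a(r)=r^{\sA}\left(\mathsf R_a\bz_0+O(r^2)+o(1)\right).\]
Subsequential limits of $a^{-2}\by_a$ solve the linearization of \eqref{eq:oder}, and such a solution is determined by its leading coefficient at $r=0$. Hence, for a fixed invertible matrix $\mathsf M$,
\[\by_a(10)=a^2\left(\mathsf M\mathsf R_a\bz_0+o(1)\right).\]

Choose $b,B>0$ with $b^2\mathsf M\mathsf R_b\bz_0=B\mathbf e'(0)$. Given a small $\delta>0$ and a large $k$, the points $\by_a(10)$ with $a=be^{-2\pi k/\omega_0\pm\delta}$ lie on opposite sides of the curve $\mathbf e$. So $\by_a(10)=\mathbf e(\alpha_k)$ for some intermediate $a$. Letting $\delta\to0$ slowly gives the stated asymptotics. The matched solution is embedded, because it is close to $aN$ at scale $a$ and $r$ increases along the rest of its profile.
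\end{proof}

\section{Stability Operator for the Minimal Hypersurface}

In this section, we study $L_N=\Delta+|A|^2$ and deform $N$ through $K$-invariant minimal hypersurfaces. All functions in this section and the next are $K$-invariant. We decompose them under $G$ into components of spin $\ell$, that is, isotypic components for the representation of dimension $2\ell+1$. This representation has a line of $K$-fixed vectors when $\ell$ is even, and no nonzero $K$-fixed vector when $\ell$ is odd.

\begin{lemma}[c.f. \cite{Sol}]\label{Lspec}
On the orbit $(r,\phi)$, $|\phi|<\frac\pi6$, functions of spin $\ell\geq4$ satisfy $-\Delta\geq r^{-2}(5+\Lambda(\phi))$. The spectrum of $-\Delta_\Gamma$ consists of simple eigenvalues $0,3,6$, with eigenfunctions $1$, $\langle V,F\rangle$, $\langle V,\nu\rangle$, and of eigenvalues at least $8$.
\end{lemma}

\begin{proof}
By the Peter-Weyl theorem, $-\Delta$ acts in spin $\ell$ as $(2r)^{-2}\sum d_i^{-2}X_i^2$ on the $D_2$-fixed vectors of the representation. Here the Hermitian generators satisfy $\sum X_i^2=\ell(\ell+1)$ and $0\leq X_i^2\leq\ell^2$. By symmetry we may assume $\phi\geq0$, so that $d_1\geq d_2\geq d_3$. For $\ell\geq4$,
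\[\frac14\sum\frac{X_i^2}{d_i^2}\geq\frac14\left(\frac{\ell^2}{d_1^2}+\frac{\ell}{d_2^2}\right)\geq\frac4{d_1^2}+\frac1{d_2^2}=5+\Lambda(\phi).\]
Note that $\Lambda(0)=3$. In spin $2$ the $D_2$-fixed space has dimension two and gives the functions $\langle V,F\rangle$ and $\langle V,\nu\rangle$. Their eigenvalues are $3$ and $6$, since $\Gamma^3\subset S^4$ is minimal with $|A|^2=6$.
\end{proof}

Let $Y_0=1$, and let $Y_1$ be the multiple of $\langle V,F\rangle$ with mean square $1$ on $\Gamma$. The stability operator of the cone is
\[L_{\cC}=\partial_r^2+3r^{-1}\partial_r+r^{-2}(\Delta_\Gamma+6),\]
and an eigenvalue $\mu$ contributes the indicial roots $-1\pm\sqrt{\mu-5}$. The only roots with real part in $(-2,0)$ are thus $-1\pm i\omega_j$, $j=0,1$. They give the Jacobi fields
\begin{equation}\label{eq:modes}
W_P=r^{-1}\sum_{j=0}^1\re\left(P_jr^{i\omega_j}\right)Y_j,\qquad P=(P_0,P_1)\in\C^2 .
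\end{equation}
Although $N$ has infinite index, the following Liouville-type theorem holds. In what follows, we identify the end of $N$ with that of $\cC$ along the integral curves of $e_\phi$.

\begin{theorem}\label{Tliouville}
Suppose $L_Nf=0$ and $f=O(r^{-3/2})$. Then $f\equiv0$.
\end{theorem}

\begin{proof}
We may assume $f$ has a single spin $\ell$. Elliptic estimates give $\nabla f=O(r^{-5/2})$.

If $\ell=0$ or $2$, then on the end $f$ solves a system of ordinary differential equations in $\log r$, with constant coefficients up to $O(r^{-2})$. By Levinson's theorem, there is a basis of solutions asymptotic to the homogeneous solutions on $\cC$. For $\ell=0$ the exponents are $-1\pm i\omega_0$, so $f=0$. For $\ell=2$ they are $-1\pm i\omega_1$, $0$ and $-2$. So $f=cr^{-2}\langle V,\nu\rangle+o(r^{-2})$, with the corresponding expansion for $\partial_rf$, and $f=0$ if $c=0$. Apply Green's identity on $N\cap B_R$ to $f$ and the translational Jacobi field $\langle V,\nu\rangle$. The boundary integral vanishes for all $R$, and it converges to $-2c\int_\Gamma\langle V,\nu\rangle^2$. Thus $c=0$.

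Now let $\ell\geq4$. Since $N$ is minimal, $\Delta r^{-1}=-(1+3s^2)r^{-3}$. Expanding $\int(Tf+r^{-1}f\cos\sigma)^2\geq0$ and integrating by parts gives
\[\int_N(Tf)^2\geq\int_N(1+3s^2)\,r^{-2}f^2 .\]
Adding the estimate of Lemma \ref{Lspec} for the orbit directions, we get
\[0=\int_N|\nabla f|^2-|A|^2f^2\geq\int_N\left(6+3s^2+\Lambda(\phi)-r^2|A|^2\right)r^{-2}f^2 .\]
All boundary terms on $\partial B_R$ here are $O(R^{-1})$. Lemma \ref{Lcurv} now shows $f\equiv0$.
\end{proof}

We next parametrize the hypersurfaces near $N$. Fix $r_1$ so large that $|\phi|<\frac\pi{24}$ on $N\setminus B_{r_1}$. Choose a smooth $G$-invariant vector field $\xi$ with $\langle\xi,\nu\rangle>0$ on $N$ and with $\xi=e_\phi$ on $\{r\geq r_1,\ |\phi|\leq\frac\pi{12}\}$. For a function $w$ on $N$, let $N[w]$ be obtained by moving each $x\in N$ along $\xi$ for time $w(x)$. It is properly embedded when $w/r$ and $\nabla w$ are small. Evaluating on $N[w]$, define
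\[\cH(w)=\frac{H}{\langle\xi,\nu\rangle},\qquad\cD(w)=-\frac{\langle F,\nu\rangle}{\langle\xi,\nu\rangle}.\]
For $r\geq r_1$ we have $N[w]=\{\phi=u/r\}$ with $u=u_N+w$. Since the normal is parallel to $\nabla(\phi-u/r)$, there
\begin{equation}\label{eq:end}
\cD(w)=r\partial_ru-u,\qquad\cH(w)=L_\cC u+\cQ(u).
\end{equation}
By scale invariance,
\begin{equation}\label{eq:Q}
\cQ(u)=\mathsf a(u/r,\nabla u)\cdot\nabla^2u+r^{-1}\mathsf b(u/r,\nabla u),
\end{equation}
where $\mathsf a$ and $\mathsf b$ are smooth, depend also on the point of $\Gamma$, and vanish at $(0,0)$ to first and second order respectively. If $N[w]$ is minimal, the linearization $D\cH(w)$ is its stability operator conjugated by $\langle\xi,\nu\rangle=1+O(r^{-4})$. We write $J=D\cH(0)$.

Let $C^{k}_\gamma$ be the space of functions on $N$ whose scale-invariant $C^{k,1/2}$ norms on balls of radius comparable to $r$ are $O(r^\gamma)$. Fix a cutoff $\chi$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$, and let
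\[\cX=C^2_{-3/2}\oplus\{\chi(r/r_1)W_P:P\in\C^2\}.\]
We call $P$ the \emph{amplitude} of an element of $\cX$.

We use two facts from Lockhart-McOwen \cite{LM} (see \cite{Mar} for H\"older spaces). First, if $\gamma$ is not the real part of an indicial root, then $L_N:C^2_\gamma\to C^0_{\gamma-2}$ is Fredholm, and its image is the annihilator of its kernel in $C^2_{-2-\gamma}$. Second, if $f\in C^2_{-1/2}$ and $L_Nf\in C^0_{-7/2}$, then $f\in\cX$. Together with Theorem \ref{Tliouville}, they show that
\begin{equation}\label{eq:onto}
J:C^2_{-1/2}\to C^0_{-5/2}\quad\text{and}\quad J:\cX\to C^0_{-7/2}\quad\text{are surjective.}
\end{equation}
Let $\kappa$ be the dimension of their common kernel. Then $J$ has index $-\kappa$ on $C^2_{-3/2}$, and hence index $4-\kappa$ on $\cX$. So $\kappa=2$.

\begin{proposition}\label{Pfamily}
The solutions of $\cH(w)=0$ near $0\in\cX$ form a smooth surface $\cM$. Let $Z(w)=(Z_0,Z_1)$ be the amplitude of $u_N+w$. After shrinking $\cM$:
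\begin{enumerate}
\item $Z:\cM\to\C^2$ is an immersion, $Z_0\neq0$, and $Z_1\neq0$ at points arbitrarily close to $0$.
\item Wherever $Z_1\neq0$, the image of $dZ$ has a basis
\[\mathbf d=\big((2-i\omega_0)Z_0,\,(2-i\omega_1)Z_1\big),\qquad\mathbf e=(\zeta Z_0,\,\eta Z_1)\]
with $\zeta\in\C\setminus\{0\}$ and $\eta\in\R$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:end} and \eqref{eq:Q}, $\cH:\cX\to C^0_{-7/2}$ is smooth near $0$. So $\cM$ exists by \eqref{eq:onto} and the implicit function theorem. We have $Z(0)=(Z_*,0)$, and $dZ$ is injective at $0$ by Theorem \ref{Tliouville}.

Two elements of $T_w\cM$, with amplitudes $P$ and $P'$, give two Jacobi fields on $N[w]$. Applying Green's identity on $N[w]\cap B_R$ and letting $R\to\infty$ yields
\begin{equation}\label{eq:lagr}
\omega_0\im\left(\overline{P_0}P_0'\right)+\omega_1\im\left(\overline{P_1}P_1'\right)=0 .
\end{equation}
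In particular, the image of $dZ$ at $0$ is not $\C\times\{0\}$. This proves (1).

Dilations of $N[w]$ show that $-\cD(w)$ is in the kernel of $D\cH(w)$. It lies in $\cX$ by Schauder estimates, and its amplitude is $\mathbf d$ by \eqref{eq:end}. The image of $dZ$ is a plane, so it contains a nonzero vector $\mathbf e$ whose second entry is a real multiple $\eta Z_1$ of $Z_1$. This vector is independent of $\mathbf d$. If its first entry vanished, then \eqref{eq:lagr} applied to $\mathbf d$ and $\mathbf e$ would give $\omega_1^2\eta|Z_1|^2=0$, and so $\mathbf e=0$. This proves (2).
\end{proof}

\section{Asymptotically Conical Self-Expanders}

In this section, we perturb small copies of $N[w]$ to self-expanders and compute their asymptotic cones. Our goal is the following.

\begin{proposition}\label{Pglue}
After shrinking $\cM$, there are $a_0,C>0$ and $c_0,c_1\in\C\setminus\{0\}$ with the following property. For $0<a<a_0$ and $w\in\cM$, there are a $K$-invariant self-expander $\Sigma_{a,w}$, diffeomorphic to $N$, and real numbers $\beta_0(a,w)$, $\beta_1(a,w)$ such that:
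\begin{enumerate}
\item If $\beta_1=0$, then $\Sigma_{a,w}$ is asymptotic to $\cC_{\beta_0}$.
\item $\beta_j$ is continuous in $w$, and uniformly in $w$ as $a\to0$,
\[a^{-2}\beta_j(a,w)=\re\left(c_j\,a^{-i\omega_j}Z_j(w)\right)+o(1).\]
\item $C^{-1}\leq a\sup|A|\leq C$. If $|Z_1(w)|\geq\delta>0$ and $a$ is small depending on $\delta$, then $\Sigma_{a,w}$ is not $G$-invariant.
\end{enumerate}
\end{proposition}

Before giving the proof, we develop the linear theory. Let $\varrho_a=\min\{r,1/a\}$. Denote by $|f|_{k,x}$ the scale-invariant $C^{k,1/2}$ norm of $f$ on a ball about $x$ whose radius is a small fixed multiple of $\varrho_a(x)$. On $N$, or on $\cC\setminus\{0\}$, define spaces $\cF_a$ and $\cE_a$ by the norms
\[\|h\|_{\cF_a}=\sup_x r^{1/2}\varrho_a^2\,|h|_{0,x},\qquad\|f\|_{\cE_a}=\sup_xr^{1/2}|\tilde f|_{2,x}+a^{-3/2}(|\beta_0|+|\beta_1|),\]
where the elements of $\cE_a$ are written as
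\begin{equation}\label{eq:split}
f=\tilde f+\chi(ar)\,r\,(\beta_0Y_0+\beta_1Y_1).
\end{equation}
On the cone, put $\cL_a=L_\cC+\frac{a^2}2(r\partial_r-1)$ and $\cL=\cL_1$.

\begin{lemma}\label{Lcone}
On $\cC\setminus\{0\}$, the operator $\cL_a$ has a linear right inverse $\cF_a\to\cE_a$ with norm independent of $a$. Moreover, there are $c_0,c_1\in\C\setminus\{0\}$ such that a solution of $\cL(y(r)Y_j)=0$ with $y=r^{-1}\re(Pr^{i\omega_j})+o(r^{-1})$ as $r\to0$ satisfies
\[y=\re(c_jP)\,r+O(r^{-1/2})\quad\text{as }r\to\infty .\]
\end{lemma}

\begin{proof}
The map $f\mapsto a^{1/2}f(a\,\cdot)$ is an isometry $\cE_1\to\cE_a$, so we may take $a=1$. For $r\geq4$, the zeroth order coefficient of $\cL$ is negative and
\begin{equation}\label{eq:super}
\cL r^{-1/2}=\tfrac{21}4r^{-5/2}-\tfrac34r^{-1/2}\leq-\tfrac14r^{-1/2}.
\end{equation}
Let $\|h\|_{\cF_1}\leq1$. We solve $\cL f=h$ separately for three components of $h$.

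Suppose first that $h=h_j(r)Y_j$, so the equation is an ordinary differential equation. Near $r=0$ its homogeneous solutions are $r^{-1}\re(Pr^{i\omega_j})+O(r)$, $P\in\C$, with Wronskian comparable to $r^{-3}$. Variation of parameters from $r=0$ gives a solution which is $O(r^{-1/2})$ on $(0,4]$. On $[4,\infty)$, the barrier \eqref{eq:super} solves the Dirichlet problem in the class $O(r^{-1/2})$. Since $\cL(rY_j)=O(r^{-1})$, there is a basis of homogeneous solutions of the form $O(r^{-1/2})$ and $r+O(r^{-1/2})$. Therefore our solution is $\beta_jr+O(r^{-1/2})$ at infinity, with $\beta_j$ bounded. The slope at infinity of a homogeneous solution is a nonzero real linear function of $P$, and this defines $c_j$.

Suppose next that $h$ is orthogonal to $Y_0$ and $Y_1$ on each slice $r\Gamma$. We solve the Dirichlet problem on $\{\delta\leq r\leq1/\delta\}$ among functions with the same property. Let $y(r)$ be the root mean square of a solution $f$ on $r\Gamma$. By Lemma \ref{Lspec}, wherever $y>0$,
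\[y''+\left(\frac3r+\frac r2\right)y'-\frac y2\geq-C\left(r^{-5/2}+r^{-1/2}\right).\]
The operator on the left sends $r^{-1/2}$ to $-\frac34(r^{-5/2}+r^{-1/2})$. The maximum principle gives uniqueness, hence solvability, and $y\leq Cr^{-1/2}$. We obtain $|f|\leq Cr^{-1/2}$ from local elliptic estimates when $r\leq4$, and then from \eqref{eq:super} when $r\geq4$. Now let $\delta\to0$. Comparison of $y$ with small multiples of $r^{-1}+1$ shows that the limit is unique, so it depends linearly on $h$.

In each case, $|\tilde f|\leq Cr^{-1/2}$ and $\|\cL\tilde f\|_{\cF_1}\leq C$. For bounded $r$, the H\"older estimates follow from elliptic Schauder theory. For large $r$, note that $U=\sqrt t\,\tilde f(x/\sqrt t)$ solves
\[\partial_tU-L_\cC U=-t^{-1/2}(\cL\tilde f)(x/\sqrt t),\qquad\tfrac12\leq t\leq1 .\]
We apply Brandt's interior estimate \cite{Brandt} on unit balls. It bounds the spatial $C^{2,1/2}$ norm of $U$ in terms of $\sup|U|$ and the spatial $C^{0,1/2}$ norms of the right side, with no regularity in time required.
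\end{proof}

On $N$, let $J_a=J+\frac{a^2}2\chi(r/r_1)(r\partial_r-1)$. We record two consequences of the definitions. For $f\in\cE_a$ on $N$,
\begin{equation}\label{eq:bounds}
\left\|(\nabla^2f,\ r^{-1}\nabla f,\ r^{-2}f)\right\|_{\cF_a}+\sup_x\left|(f/r,\nabla f)\right|_{0,x}\leq C\|f\|_{\cE_a},
\end{equation}
and the inclusion $\cX\subset\cE_a$ has norm bounded independently of $a$.

\begin{lemma}\label{Linverse}
For small $a$, the operator $J_a$ has a linear right inverse $\mathcal G_a:\cF_a\to\cE_a$ with norm bounded independently of $a$.
\end{lemma}

\begin{proof}
We use a standard parametrix. Let $\mathcal G'$ be a right inverse of the first map in \eqref{eq:onto}, and let $\mathcal G''$ be the right inverse of $\cL_a$. Put $\theta=\chi(a^{1/2}r)$. Choose radial cutoffs $\chi_1,\chi_2$ such that $\chi_1$ falls from $1$ to $0$ on $[a^{-2/3},a^{-3/4}]$, $\chi_2$ rises from $0$ to $1$ on $[a^{-1/4},a^{-1/3}]$, and $r^k|\nabla^k\chi_i|\leq C/|\log a|$ for $k=1,2,3$. Define
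\[\mathcal Gh=\chi_1\mathcal G'((1-\theta)h)+\chi_2\mathcal G''(\theta h).\]
The error $J_a\mathcal Gh-h$ has three sources. The commutators with $\chi_i$ have operator norm $O(1/|\log a|)$. On the support of $\chi_1$, the relative size of $J_a-J$ is $O(a^2r^2)=O(a^{1/2})$. On the support of $\chi_2$, the relative size of $J_a-\cL_a=D\cQ(u_N)$ is $O(r^{-2})=O(a^{1/2})$, by \eqref{eq:bounds}. So $J_a\mathcal G$ is close to the identity of $\cF_a$, and we set $\mathcal G_a=\mathcal G(J_a\mathcal G)^{-1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pglue}]
The hypersurface $aN[w+f]$ is a self-expander if and only if $J_af+\mathcal R(f)=0$, where
\[\mathcal R(f)=\cH(w+f)+\tfrac{a^2}2\cD(w+f)-J_af .\]
Since $\cH(w)=0$ and $\cD(w)\in C^1_{-1}$, we have $\|\mathcal R(0)\|_{\cF_a}\leq Ca^{1/2}$. By \eqref{eq:end}, the drift terms cancel exactly in $D\mathcal R$ when $r\geq2r_1$. Hence \eqref{eq:Q} and \eqref{eq:bounds} give
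\[\|D\mathcal R(f)\|_{\cE_a\to\cF_a}\leq C\left(\|w\|_\cX+\|f\|_{\cE_a}+a^2\right).\]
If $\cM$ and $a$ are small, $f\mapsto-\mathcal G_a\mathcal R(f)$ is thus a contraction of a ball of radius $Ca^{1/2}$ in $\cE_a$. Its fixed point $f$ depends continuously on $w$. Let $\Sigma_{a,w}=aN[w+f]$, and define $\beta_j$ by \eqref{eq:split}, so that $\beta_j=O(a^2)$. This hypersurface is properly embedded, and it is smooth by elliptic regularity. The curvature bounds in (3) hold because $w+f$ is small in $\cE_a$ and $N$ is not flat.

The end of $\Sigma_{a,w}$ is $\{\phi=a^2U_a/r\}$, where $U_a(x)=a^{-1}(u_N+w+f)(x/a)$. Our estimates give
\begin{equation}\label{eq:U}
\begin{aligned}
U_a={}&\sum_{j=0}^1\left(r^{-1}\re\left(a^{-i\omega_j}Z_jr^{i\omega_j}\right)+a^{-2}\beta_j\chi(r)\,r\right)Y_j\\
&+O\left(a^{1/2}r^{-3/2}+r^{-1/2}\right),
\end{aligned}
\end{equation}
where the error is measured in $C^{2,1/2}$ at scale $\varrho_1$.

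Suppose $\beta_1=0$. Then $\sqrt t\,a^2U_a(x/\sqrt t)$ solves the quasilinear parabolic equation for graphical MCF. By \eqref{eq:U}, it converges in $C^1_{loc}(\cC\setminus\{0\})$ to the smooth function $\beta_0r$ as $t\to0$. Parabolic regularity up to the initial time makes this convergence smooth, which proves (1).

Now consider any sequences $a\to0$ and $w\in\cM$. After passing to a subsequence, $a^{-i\omega_j}Z_j\to P_j$, $a^{-2}\beta_j\to b_j$, and $U_a\to U$ in $C^2_{loc}(\cC\setminus\{0\})$. Since $\cL U_a=-a^{-2}\cQ(a^2U_a)\to0$, we have $\cL U=0$. By \eqref{eq:U}, the $Y_j$-component of $U$ has leading coefficient $P_j$ at $r=0$ and slope $b_j$ at infinity. Lemma \ref{Lcone} gives $b_j=\re(c_jP_j)$, which proves (2). If $|Z_1|\geq\delta$ along the sequence, then $P_1\neq0$, so $U_a$ is eventually not radial. This completes (3).
\end{proof}

\section{Closed Flows}

In this section, we realize $S_k$ as a singularity of an invariant closed flow. Without the requirement of invariance, such flows were constructed in \cite{LZ,CLSZ}. We include a direct proof, in which all functions are $G$-invariant.

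\begin{proposition}[c.f. \cite{LZ,CLSZ}]\label{Pclosed}
Let $S=S_k$ and $\alpha=\alpha_k$. There is a smooth MCF $M_t$, $-T\leq t<0$, of $G$-invariant embedded $4$-spheres such that:
\begin{enumerate}
\item $\lambda^{-1}M_{\lambda^2t}\to\sqrt{-t}\,S$ locally smoothly for $t<0$, as $\lambda\to0$.
\item As $t\to0$, $M_t$ converges as varifolds, and smoothly away from the origin, to a compact set $M_0$ which is smooth and embedded away from the origin. Near the origin, $M_0$ is the normal graph over $\cC_\alpha$ of a function $h$ with $|\nabla^jh|\leq C_jr^{2-j}$ for all $j\geq0$.
\end{enumerate}
\end{proposition}

\begin{proof}
The flow $S_t=\sqrt{-t}\,S$ extends smoothly to $t=0$ away from the origin. It has bounded geometry at the scale $\rho=(r^2-t)^{1/2}$. Let $\tilde M_0$ have a profile which follows the ray $\phi=\alpha$ for $r\leq8$, then stays in $r\geq8$, and ends on the wall $\phi=\frac\pi6$ along an arc $r=\mathrm{const}$. For small $t<0$, let $\tilde M_t$ agree with $S_t$ in $B_6$. Outside $B_5$, let it be a normal graph over $\tilde M_0$, whose height interpolates by a radial cutoff between the height of $S_t$ and $tH_{\tilde M_0}$. The profile of $\tilde M_t$ joins the two walls, so $\tilde M_t$ is an embedded $4$-sphere. The difference $E$ between its mean curvature and its normal speed vanishes in $B_6$, and is smooth and $O(|t|)$ elsewhere.

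The normal graph of $u$ over $\tilde M_t$ moves by MCF if and only if
\begin{equation}\label{eq:para}
\cP u:=\left(\partial_t-\Delta-|A|^2\right)u=E+\mathcal N(u).
\end{equation}
Here $\partial_t$ is taken along normal trajectories, and $\rho\mathcal N(u)$ is smooth and at least quadratic in $(u/\rho,\nabla u,\rho\nabla^2u)$.

The operator $L_S=\Delta-\frac12\langle F,\nabla\,\cdot\,\rangle+|A|^2+\frac12$ has discrete spectrum in $L^2(S,e^{-r^2/4})$. Fix $p\in(2,3)$ such that $\kappa=\frac{p-1}2$ is not an eigenvalue of $-L_S$. On $-T\leq t<0$, we measure $u$ by $\|u\|_2$, the supremum of $\rho^{-p}$ times the scale-invariant parabolic $C^{2,1/2}$ norm on backward cylinders of radius comparable to $\rho$. We define $\|f\|_0$ likewise, with $\rho^{2-p}$ and $C^{0,1/2}$. We claim that $\cP$ has a right inverse which is bounded in these norms, uniformly for small $T$.

We first solve $\cP u=f$ on $S_t$, for $f$ supported in $B_3$ with $\|f\|_0\leq1$. Put $\tau=-\log(-t)$ and $v(y,\tau)=e^{\tau/2}u(e^{-\tau/2}y,t)$. The equation becomes $\partial_\tau v=L_Sv+g$ for $\tau\geq\tau_0=-\log T$, with $\|g\|_{L^2}\leq Ce^{-\kappa\tau}$. Let $\varphi_j$ be the finitely many orthonormal eigenfunctions of $-L_S$ with eigenvalues $\lambda_j<\kappa$. Fix smooth compactly supported $\zeta_j$ with $\langle\zeta_i,\varphi_j\rangle=\delta_{ij}$. Take the solution, bounded on compact time intervals, with initial value
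\[v(\tau_0)=-\sum_j\zeta_j\int_{\tau_0}^\infty e^{\lambda_j(\tau-\tau_0)}\langle g(\tau),\varphi_j\rangle\,d\tau .\]
Then $\langle v(\tau),\varphi_j\rangle=-\int_\tau^\infty e^{\lambda_j(\tau'-\tau)}\langle g(\tau'),\varphi_j\rangle d\tau'$, while the other eigenvalues exceed $\kappa$. Hence $\|v\|_{L^2}\leq Ce^{-\kappa\tau}$. Local parabolic estimates give $|u|\leq C_R\rho^p$ on $\{r\leq R\sqrt{-t}\}$ for each $R$.

Outside this region we use a barrier. For $q=p$ and $q=p-2$ we have $|\cP r^q|\leq Cr^{q-2}$. So if $C_1$ and then $R$ are large, the function $b=r^p+C_1t\,r^{p-2}$ satisfies
\[b\geq\tfrac12r^p,\qquad\cP b\geq r^{p-2}\qquad\text{on }\{r\geq R\sqrt{-t}\}.\]
For large $R$, $u$ vanishes in this region at $t=-T$. The maximum principle gives $|u|\leq C\rho^p$ everywhere, and Schauder estimates give $\|u\|_2\leq C$.

Given a general $f$ on $\tilde M_t$, use a cutoff to write $f=f_1+f_2$, with $f_1$ supported in $B_3$ and $f_2$ supported outside $B_2$. Let $u_1$ solve $\cP u_1=f_1$ on $S_t$ as above. Let $u_2$ solve $\cP u_2=f_2$, with zero initial and boundary values, on the part of $\tilde M_t$ swept out by the normal trajectories through $\tilde M_0\setminus B_{1/2}$. Cut off $u_1$ in $\{4\leq r\leq5\}$ and $u_2$ in $\{1\leq r\leq\frac32\}$, and add them. Near each of these annuli, $u_i$ solves the homogeneous equation with zero initial value. Extending it by zero to earlier times, we see that all its derivatives there are $O(T)\|f\|_0$. The cutoff errors are therefore small, and a Neumann series proves the claim.

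Since $\|E\|_0\leq CT^{3/4}$ and $p>1$, the contraction mapping theorem now solves \eqref{eq:para} with $\|u\|_2\leq CT^{3/4}$. The graph $M_t$ is embedded and invariant, and it is smooth after we decrease $T$. Interior estimates give $|\nabla^ju|\leq C_j\rho^{p-j}$ near the origin, up to $t=0$. This implies (1) and (2).
\end{proof}

To continue the flow, we use the following result.

\begin{theorem}[J. Chen {\cite[Theorem 1.1]{JC}}]\label{TJC}
Let $\cC'\subset\R^{n+1}$ be a cone with smooth embedded link. Let $M_0$ be a compact hypersurface, smooth and embedded away from the origin. Suppose that near the origin $M_0$ is the normal graph over $\cC'$ of a function $h$ with $|\nabla^jh|\leq C_jr^{1+\delta-j}$ for all $j\geq0$ and some $\delta>0$. Let $\Sigma$ be a connected self-expander asymptotic to $\cC'$. Then there is a smooth MCF $M_t$, $0<t\leq T'$, of closed embedded hypersurfaces which converges to $M_0$ as $t\to0$, as varifolds and smoothly away from the origin. Moreover, $\lambda^{-1}M_{\lambda^2t}\to\sqrt t\,\Sigma$ locally smoothly for $t>0$, as $\lambda\to0$.
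\end{theorem}

\section{Main Results}

We can now combine the preceding sections. The first task is to solve the equations $\beta_0=\alpha_k$ and $\beta_1=0$.

\begin{proof}[Proof of Theorem \ref{Tmain}]
Let $\cM$ be as in Proposition \ref{Pglue}. Fix $w_*\in\cM$ with $Z_1(w_*)\neq0$, and let $\mathbf d,\mathbf e,\zeta$ be given by Proposition \ref{Pfamily} at $w_*$. Consider the logarithmic spiral
\[\gamma(\tau)=c_0Z_0(w_*)\,e^{(2-i\omega_0)\tau}.\]
We call $\tau$ \emph{admissible} if $\re\gamma(\tau)=B$ and $\re(\zeta\gamma(\tau))\neq0$. For a fixed $\tau_*$ and every large integer $l$, the spiral crosses the line $\{\re=B\}$ at some $\tau=\tau_*+\pi l/\omega_0+o(1)$. Since $B\neq0$ and $\zeta\neq0$, the line contains at most one point $x$ with $\re(\zeta x)=0$. So all but at most one of these crossings are admissible.

Fix an admissible $\tau$, and put
\[a=e^{\tau-2\pi k/\omega_0},\qquad\vartheta_k=e^{2\pi ik\omega_1/\omega_0}.\]
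By Propositions \ref{Pshrink} and \ref{Pglue}(2), uniformly in $w$ as $k\to\infty$,
\begin{equation}\label{eq:match}
\left(e^{4\pi k/\omega_0}\big(\beta_0(a,w)-\alpha_k\big),\ a^{-2}\beta_1(a,w)\right)=\Psi_{\vartheta_k}(w)+o(1),
\end{equation}
where for $|\vartheta|=1$ we define
\[\Psi_\vartheta(w)=\left(\re\left(c_0e^{(2-i\omega_0)\tau}Z_0(w)\right)-B,\ \re\left(c_1\vartheta e^{-i\omega_1\tau}Z_1(w)\right)\right).\]

Define $\vartheta(\tau)$ by $c_1\vartheta(\tau)e^{-i\omega_1\tau}Z_1(w_*)=i|c_1Z_1(w_*)|$. Then $\Psi_{\vartheta(\tau)}(w_*)=0$. The differential of $\Psi_{\vartheta(\tau)}$ at $w_*$ sends the tangent vectors corresponding to $\mathbf e$ and $\mathbf d$ to
\[\big(\re(\zeta\gamma(\tau)),\,0\big)\qquad\text{and}\qquad\big(*,\ \omega_1|c_1Z_1(w_*)|\big),\]
so it is invertible. Hence we can choose a closed disc $D\subset\cM$ about $w_*$, on which $Z_1\neq0$, and an open arc $I_\tau\ni\vartheta(\tau)$, such that for $\vartheta\in I_\tau$ the map $\Psi_\vartheta$ is uniformly bounded away from zero on $\partial D$ and has degree $\pm1$. The left side of \eqref{eq:match} is continuous in $w$. It therefore has a zero $w\in D$ for every large $k$ with $\vartheta_k\in I_\tau$. By Proposition \ref{Pglue}, the self-expander $\Sigma_{a,w}$ is then asymptotic to $\cC_{\alpha_k}$ and is not $G$-invariant. Since $K$ is a maximal closed subgroup of $G$, its stabilizer is exactly $K$.

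We now use that $\omega_1/\omega_0=\sqrt{2/5}$ is irrational. As $\vartheta(\tau)$ is a constant multiple of $e^{i\omega_1\tau}$, its values at admissible $\tau$ beyond any given bound are dense in the circle. So we can choose admissible $\tau_1<\dots<\tau_m$ inductively, with gaps as large as we like, such that $I_{\tau_1}\cap\dots\cap I_{\tau_m}\neq\emptyset$. By irrationality again, this open set contains $\vartheta_k$ for infinitely many $k$. For each such large $k$, we obtain $m$ self-expanders asymptotic to the cone of $S_k$. If the gaps are large, Proposition \ref{Pglue}(3) shows that they have different values of $\sup|A|$, so they are pairwise non-congruent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tclosed}]
Take the flow of Proposition \ref{Pclosed} for $t\leq0$, and apply Theorem \ref{TJC} to $M_0$ and $\Sigma$ for $t>0$. Away from the origin both flows extend smoothly to $t=0$ with the same time slice, so they join smoothly there. They converge to $M_0$ as varifolds from both sides, so Brakke's inequality holds across $t=0$. If $M_{t_i}$ were $G$-invariant for some sequence $t_i\downarrow0$, then $\Sigma=\lim t_i^{-1/2}M_{t_i}$ would be $G$-invariant. The theorem follows by decreasing $T'$.
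\end{proof}

Finally, we turn to round and quadratic cones. In contrast to Cartan's cones, their symmetry groups are generated by reflections.

\begin{proof}[Proof of Theorem \ref{Trigid}]
Let $\Sigma^n\subset\R^{n+1}$ be the self-expander and $\cC'$ its cone. Let $e$ be a unit vector in $\R^n$ in the round case, and in $\R^p$ or $\R^q$ in the quadratic case. It suffices to prove that $\Sigma$ is symmetric under reflection in $e^\perp$. Let $\Omega$ be the side of $\cC'$ with $e\notin\overline\Omega$. Each line parallel to $e$ meets $\overline\Omega$ in a segment centered on $e^\perp$, or not at all. Let $\Omega_t$ be the closed region bounded by $M_t=\sqrt t\,\Sigma$ which corresponds to $\Omega$ at infinity.

Fix $\lambda>0$. Let $M_t^*$ be the reflection of $M_t\cap\{\langle x,e\rangle\geq\lambda\}$ in the hyperplane $\{\langle x,e\rangle=\lambda\}$, and let $d=\operatorname{dist}(\cdot,\Omega_t)$. We claim $d=0$ on $M_t^*$ for $0<t\leq1$. This is clear on $\partial M_t^*$. Since $|\langle F,\nu\rangle|=2|H|=O(r^{-1})$, $\Sigma$ lies within bounded distance of $\cC'$. So $\sup_{M_t^*}d$ is a continuous function of $t$ bounded by $C\sqrt t$.

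Since $2\lambda e\notin\cC'$, the set $M_t^*$ avoids a fixed ball about the origin for small $t$. Outside a smaller ball, and everywhere at later times, $M_t$ has bounded curvature and a uniform tubular neighborhood. Hence there is $\delta>0$ such that, at points of $M_t^*$ with $0<d<\delta$, the function $d$ is smooth and
\[|D^2d|\leq C,\qquad\partial_td-\Delta_{\R^{n+1}}d=\sum_i\frac{\kappa_i^2\,d}{1-\kappa_id}\leq Cd .\]
Here $\kappa_i$ are the principal curvatures at the nearest point of $M_t$. Using $D^2d(Dd,\cdot)=0$, we find along the flow $M_t^*$ that $(\partial_t-\Delta)d\leq Cd+C|\nabla d|^2$. After decreasing $\delta$, this gives
\[(\partial_t-\Delta)\,d^2\leq2Cd^2 .\]
The function $1+|x|^2+2nt$ solves the heat equation along $M_t^*$. Comparing $d^2$ with arbitrarily small multiples of $e^{3Ct}(1+|x|^2+2nt)$ shows that $d=0$ for as long as $\sup d<\delta$. The claim follows by continuity.

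Now let $x\in\Omega_1$ with $\langle x,e\rangle>0$. The ray from $x$ in the direction $e$ leaves $\Omega_1$, so it contains a point $x'\in\Sigma$. Applying the claim to $x'$ for all $\lambda\in(0,\langle x',e\rangle]$ shows that $\Omega_1$ contains the segment from $x'$ to its reflection in $e^\perp$. In particular it contains the reflection of $x$. The same argument applies to $-e$. Thus $\Omega_1$, and hence $\Sigma$, is symmetric.
\end{proof}

\end{document}
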